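\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\hdim}{dim_H}
\DeclareMathOperator{\pdim}{dim_P}

\title[Furstenberg sets of small packing dimension]{An improved bound for Furstenberg sets of small packing dimension}
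\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $0<s<t<2-s$. By a theorem of Ren and Wang, the least Hausdorff dimension of a planar $(s,t)$-Furstenberg set is $(3s+t)/2$. We show that this bound improves by a positive constant unless the packing dimension of the set is at least $1+\min\{t,1\}-\eta$. The threshold $1+\min\{t,1\}$ is optimal. In particular, every classical Furstenberg set of minimal Hausdorff dimension has packing dimension $2$. We also determine the branching that is possible along the lines of an extremal configuration.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $s\in(0,1]$ and $t\in(0,2]$. A set $E\subset\R^2$ is an \emph{$(s,t)$-Furstenberg set} if it meets every member of a family $\Omega$ of lines in Hausdorff dimension at least $s$, where $\hdim\Omega\ge t$. The classical problem, with a line in each direction, goes back to Furstenberg and Wolff \cite{Wolff} and falls under the case $t=1$.

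Building on work of Katz--Tao \cite{KT} and Bourgain \cite{Bourgain}, H\'era, Shmerkin and Yavicoli \cite{HSY} proved that $\hdim E\ge 2s+c(s)$ when $t=2s\le1$. Orponen and Shmerkin obtained such a gain for all $s<1$ and $t>s$ \cite{OS1}, and then the sharp estimate for almost regular families of lines \cite{OS2}. Finally, Ren and Wang \cite{RW} proved that
\begin{equation}\label{eq:RW}
\hdim E\ge\min\Big\{s+t,\ \frac{3s+t}{2},\ s+1\Big\},
\end{equation}
which is sharp for all $s$ and $t$.

The first and third terms of \eqref{eq:RW} are attained by products of self-similar sets. The middle term is the relevant one when $s<t<2-s$. It is attained by lattice constructions \cite{KM,Wolff}, which are small only along a sparse sequence of scales. Our main result says that every set coming close to the middle term has to be very large at some other scales. We write $\pdim$ for packing dimension.

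\begin{theorem}\label{thm:main}
Given $0<s<t<2-s$ and $\eta>0$, there is $c=c(s,t,\eta)>0$ with the following property. Let $E$ be an $(s,t)$-Furstenberg set with line family $\Omega$, and suppose that one of the following holds:
\begin{enumerate}[\rm(a)]
\item $\pdim E\le 1+\min\{t,1\}-\eta$;
\item for each $\ell\in\Omega$, the set $E\cap\ell$ has a subset of Hausdorff dimension at least $s$ and packing dimension at most $1-\eta$.
\end{enumerate}
Then
\[
\hdim E\ge\frac{3s+t}{2}+c.
\]
\end{theorem}

The sets $E$ and $\Omega$ are arbitrary. In the setting of \cite{HSY}, every $(s,2s)$-Furstenberg set therefore has either $\hdim E\ge 5s/2+c$, or else $\hdim E\ge5s/2$ and $\pdim E>1+2s-\eta$. Letting $\eta\to0$ we obtain:

\begin{corollary}\label{cor:main}
If $0<s<t<2-s$ and an $(s,t)$-Furstenberg set has Hausdorff dimension $(3s+t)/2$, then its packing dimension is at least $1+\min\{t,1\}$.
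\end{corollary}

The product examples show that there is no such gain when $s<1$ and $t\notin(s,2-s)$. The case $\rho=1$ of the next proposition shows that neither threshold in Theorem \ref{thm:main} can be raised, and that Corollary \ref{cor:main} is sharp.

\begin{prop}\label{prop:ex}
Let $0<s<t<2-s$.
\begin{enumerate}[\rm(i)]
\item If $0<\rho\le1$ and $s/\rho<\min\{t,2-t\}$, there is an $(s,t)$-Furstenberg set satisfying {\rm(b)} with $\rho$ in place of $1-\eta$, such that
\[
\hdim E\le s+\frac{t+s/\rho}{2},\qquad \pdim E\le1+\min\{t,1\}.
\]
\item There is an $(s,t)$-Furstenberg set satisfying {\rm(b)} with $s$ in place of $1-\eta$, such that
\[
\hdim E\le s+t-\frac{(t-s)^2}{4(1-s)}<s+\min\{t,1\}.
\]
\end{enumerate}
\end{prop}

We do not determine the best value of $c$. Our proof uses compactness and gives no explicit bound. Part (i) suggests $s+\min\{t,(t+s/\rho)/2,1\}$ as the sharp estimate under (b), but part (ii) disproves this formula at $\rho=s$. Whether it is correct for $\rho$ close to $1$ is left open.

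Lower bounds for the packing dimension of Furstenberg sets were obtained by Orponen \cite{O1} and Shmerkin \cite{Sh} before \eqref{eq:RW} was known. Closer to Theorem \ref{thm:main} are Orponen's projection theorem for Ahlfors regular sets \cite{O2} (see also \cite{OR}) and the recent papers of Orponen--Shmerkin \cite{OS3} and Cohen--Shmerkin--Wang--Zakharov \cite{CSWZ}. The last of these gives $\hdim E\ge s+\min\{t,1\}$ when the sets on the lines carry uniformly perfect, or more generally spread-out, measures of dimension $s$. That is a local hypothesis, imposed at most locations and scales. Hypothesis (b) is only a global upper bound, and by Proposition \ref{prop:ex}(ii) the conclusion of \cite{CSWZ} fails under it.

The proof has two parts. The first is an inverse theorem at a single scale, Theorem \ref{thm:extremal}, which needs neither (a) nor (b): in an extremal configuration, the branching function along the lines is either linear or a periodic staircase. We deduce it from a description of the equality cases in a weighted form of Mann's theorem \cite{Mann}. The second part shows that a linear branching function hides a staircase at an intermediate scale.

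The discretized form of \eqref{eq:RW} is one of our tools. Three-parameter branching functions for incidences come from Cohen, Pohoata and Zakharov \cite{CPZ}. The commutator argument in \S\ref{sec:comm} is modelled on the high entropy method of Einsiedler and Katok \cite{EK}, and its conclusion is in the spirit of Hochman's inverse theorem \cite{Hochman}.

\section{Definitions and main tools}

\subsection{Notation}

Logarithms are to base $2$. We put $[z]_i=2^{-i}\lfloor2^iz\rfloor$, with $i$ rounded down if it is not an integer. We work along sequences of integers $n\to\infty$ and pass freely to subsequences. The symbol $o(1)$ refers to this limit, and \emph{with high probability} means with probability $1-o(1)$. Implicit constants may depend on $s,t,\eta$. We set
\[
\sigma=\frac{t-s}2,\qquad\tau=\frac{s+t}2,\qquad\zeta=1-\tau .
\]
These numbers are positive, and $s+\sigma=\tau$, $\sigma+\tau=t$.

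For a discrete random variable $U$, the \emph{information} $\sJ(U|V)$ is the random variable $-\log\PP(U=u|V)$ evaluated at $u=U$. Its mean is the entropy $\sH(U|V)$. Mutual information is denoted by $\sI$.

\begin{lemma}\label{lem:info}
\begin{enumerate}[\rm(i)]
\item If $U$ takes at most $N$ values given $V$, then $\sJ(U|V)\le\log N+r$ outside an event of probability $2^{-r}$.
\item We have $\sJ(U|V)\ge \sJ(U|V,V')-r$ outside an event of probability $2^{-r}$. Hence $\EE|\sJ(U|V)-\sJ(U|V,V')|\le \sI(U;V'|V)+O(1)$.
\item Suppose that, given $V_0$, the variables $V$ and $V'$ determine each other up to $O(1)$ possibilities, and so do $(U,V)$ and $(U',V')$. Then $\EE|\sJ(U|V,V_0)-\sJ(U'|V',V_0)|=O(1)$.
\item If $\PP'=\PP(\cdot|G)$, then $\sH_{\PP'}(U|V)\ge\EE_{\PP'}\sJ_{\PP}(U|V)+\log\PP(G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (i) and (ii) follow from Markov's inequality, and (iii) from (i) and the chain rule. For (iv), the conditional relative entropy of $\PP'$ with respect to $\PP$ is at most the total one, which is $-\log\PP(G)$.
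\end{proof}

\subsection{Configurations and profiles}

A \emph{configuration} is a finitely supported probability measure on $[0,1)^3$. We regard its coordinates $(x,a,b)$ as random variables. They describe the line $\ell=(a,b)$, with equation $y=ax+b$, and the point of this line with abscissa $x$. Let $D=\{(i,j,k)\in[0,1]^3:k\le i+j\}$. For $v=(i,j,k)\in D$, the \emph{$v$-cells} at scale $2^{-n}$ are the level sets of
\[
\pi_v=\big([x]_{in},\ [a]_{jn},\ [a[x]_{in}+b]_{kn}\big).
\]
Changing the abscissa by $2^{-in}$ changes the third entry by an amount that the slope $[a]_{jn}$ determines up to $O(2^{-kn})$. This gives the following facts.
\begin{itemize}
\item If $v\le v'$ coordinatewise, each $v'$-cell meets $O(1)$ $v$-cells, and each $v$-cell meets $O(2^{n|v'-v|_1})$ $v'$-cells.
\item The intersection of a $v$-cell and a $v'$-cell meets $O(1)$ $(v\vee v')$-cells.
\end{itemize}

\begin{definition}
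A sequence of configurations $\mu_n$ has \emph{profile} $f:D\to\R$ if, uniformly in $v$, at most $2^{nf(v)+o(n)}$ of the $v$-cells at scale $2^{-n}$ have positive mass, and each has mass at most $2^{-nf(v)+o(n)}$. We then write
\[
h(j)=f(0,j,j),\quad g(i)=f(i,1,1)-f(0,1,1),\quad \gamma(j)=f(1,j,1)-f(1,0,1).
\]
\end{definition}

Thus $h$ is the branching function of the set of lines, $g$ that of the points on a line, and $\gamma$ that of the lines through a point. The number $f(1,0,1)$ measures the set of points. Conditioning on events of probability $2^{-o(n)}$ does not change the profile. Also, $\sH(\pi_v)=nf(v)+o(n)$, and $\sJ(\pi_v)=nf(v)+o(n)$ with high probability. It follows that $f$ is nondecreasing and $1$-Lipschitz in each variable, and that
\begin{equation}\label{eq:submod}
f(v\vee v')+f(v\wedge v')\le f(v)+f(v')\qquad\text{if }v,v',v\wedge v'\in D.
\end{equation}

\begin{lemma}\label{lem:profile}
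\begin{enumerate}[\rm(i)]
\item Any sequence of configurations has a profile after passing to a subsequence and conditioning on events of probability at least $1/\log n$.
\item A uniform limit of profiles is a profile.
\item Let $f$ be a profile, $v_0=(i_0,j_0,i_0+j_0)$ and $0<r\le1-i_0-j_0$. Then $(f(v_0+r\,\cdot)-f(v_0))/r$ is a profile. It is obtained by conditioning on a $v_0$-cell and rescaling.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Fix an integer $Q$. Outside a set of mass $o(1)$, the numbers $\lfloor Q\sJ(\pi_v)/n\rfloor$, $v\in D\cap Q^{-1}\Z^3$, have $O_Q(1)$ possible joint values. Condition on the likeliest one. The required bounds then hold at these $v$ with error $n/Q+o(n)$ in the exponent. Now let $Q\to\infty$ slowly, and use the facts above and the Arzel\`a--Ascoli theorem. Part (ii) is a diagonal argument.

(iii) Cells of mass at least $2^{-nf(v_0)-o(n)}$ carry half of the measure. By Markov's inequality, one of them meets at most $2^{n(f(v)-f(v_0))+o(n)}$ occupied $v$-cells for all $v\ge v_0$ in a slowly growing net, and hence for all $v\ge v_0$. Let $(x_0,a_0,y_0)$ be its label. Ignoring rounding, map it to $[0,1)^3$ by
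\[
(x,a,b)\mapsto\big(2^{i_0n}(x-x_0),\ 2^{j_0n}(a-a_0),\ 2^{(i_0+j_0)n}(ax_0+b-y_0)\big).
\]
Under this map the $(v_0+rw)$-cells correspond, with bounded overlap, to the $w$-cells at scale $2^{-rn}$.
\end{proof}

When $i_0=0$, the operation in (iii) does not change the conditional law of $x$ given the line.

\subsection{Main tools}

Write $|P|_\delta$ for the $\delta$-covering number. A bounded nonempty set $P$ is a \emph{$(\delta,s,C)$-set} if $|P\cap B(z,r)|_\delta\le Cr^s|P|_\delta$ for all $z$ and all $r\ge\delta$. The following is the dual form of \cite[Theorem 4.1]{RW}.

\begin{theorem}\label{thm:RW}
Given $s\in(0,1]$, $t\in(0,2]$ and $\e>0$, there is $\kappa>0$ such that the following holds for small $\delta$. If $\Omega\subset[0,1)^2$ is a $(\delta,t,\delta^{-\kappa})$-set, and $S_\ell\subset[0,1)$ is a $(\delta,s,\delta^{-\kappa})$-set for each $\ell\in\Omega$, then
\[
\big|\{(x,ax+b):\ell=(a,b)\in\Omega,\ x\in S_\ell\}\big|_\delta\ge\delta^{-s-\min\{t,(s+t)/2,1\}+\e}.
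\]
\end{theorem}

For $p,q\ge0$, let $p\oplus q=\min\{1,p+q\}$ if both are positive, and $p\oplus q=0$ otherwise.

\begin{corollary}\label{cor:linear}
If the linear function $Xi+Aj+Yk$ is a profile, then $Y\ge X\oplus A$.
\end{corollary}
\begin{proof}
We may assume $X,A>0$. Discard first the $(1,1,1)$-cells, and then the $(0,1,1)$-cells, that have less than half the average mass. The remaining cells of either type have equal mass up to a factor $2^{o(n)}$. So Theorem \ref{thm:RW} applies with exponents $X$ and $A+Y$. It gives $Y\ge\min\{A+Y,(X+A+Y)/2,1\}$, and the claim follows since $A>0$.
\end{proof}

We need a special case of Dyson's extension of Mann's theorem \cite{Dyson}.

\begin{theorem}\label{thm:dyson}
Let $\cB_1,\cB_2,\cB_3$ be sets of nonnegative integers containing $0$. If $\sum_m|\cB_m\cap[1,r]|\ge r$ for $r=1,\dots,N$, then $N\in\cB_1+\cB_2+\cB_3$.
\end{theorem}

We also need Kneser's inequality and its inverse, in the form given by Tao \cite[Corollary 1.2 and Theorem 1.5]{Tao}. For measurable $S_1,S_2\subset\R/\Z$, let $S_1+_\delta S_2=\{1_{S_1}*1_{S_2}\ge\delta\}$.

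\begin{theorem}\label{thm:tao}
\begin{enumerate}[\rm(i)]
\item If $0<\delta<\min\{|S_1|,|S_2|\}^2$, then
\[
|S_1+_\delta S_2|\ge\min\{|S_1|+|S_2|,1\}-2\sqrt\delta .
\]
\item Let $\e>0$, and let $\delta$ be small in terms of $\e$. Suppose that $|S_1|$, $|S_2|$ and $1-|S_1|-|S_2|$ are at least $\e$, and that $|S_1+_\delta S_2|\le|S_1|+|S_2|+\delta$. Then $S_2$ differs by measure at most $\e$ from the preimage of an arc under a map $z\mapsto mz$, $m\ge1$.
\end{enumerate}
\end{theorem}

Finally, we use Frostman's construction stopped at level $n$. A set in the unit cube with Hausdorff content $\mathcal H^u_\infty\ge\kappa$ carries a finitely supported probability measure that gives mass $O(\kappa^{-1}r^u)$ to each ball of radius $r\ge2^{-n}$.

\section{Discretization and initial reductions}

\subsection{Thin sequences}

The first lemma reduces case (a) of Theorem \ref{thm:main} to case (b). Indeed, $\eta$ may be taken small, and removing a set of lines of dimension less than $t$ does not affect the inequality $\hdim\Omega\ge t$.

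\begin{lemma}
Let $0<2\eta<t_0\le1$. If $\pdim E<1+t_0-4\eta$, then the lines $\ell$ with $\pdim(E\cap\ell)>1-\eta$ form a set of Hausdorff dimension at most $u=t_0-2\eta$.
\end{lemma}
\begin{proof}
By countable stability, we may assume that $E$ is bounded and has upper box dimension less than $1+t_0-4\eta$. Suppose that the claim fails. Then for arbitrarily small $\delta=2^{-n}$, the lines with $|E\cap\ell|_\delta\ge\delta^{\eta-1}$ have $\mathcal H_\infty^u$-content at least $n^{-2}$. Let $\nu$ be a Frostman measure on them.

For each such line, choose a set $E_\ell$ of area comparable to $\delta^{1+\eta}$ in the $\delta$-neighbourhood of $E\cap\ell$. Then
\[
\iint|E_\ell\cap E_{\ell'}|\,d\nu\,d\nu\lesssim\iint\frac{\delta^2\,d\nu\,d\nu}{\delta+d(\ell,\ell')}\lesssim n^2\delta^{1+u}.
\]
By Cauchy--Schwarz, $|E|_\delta\gtrsim n^{-2}\delta^{-(1+t_0-4\eta)}$, a contradiction.
\end{proof}

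From now on $\rho=1-\eta/2$.

\begin{definition}
A sequence of configurations is \emph{thin} if there are $C$ and $\e_n\to0$ such that, for each line $\ell$ in the support and each $i\le n$, the law of $[x]_i$ given $\ell$ has at most $(\log n)^C2^{\rho i}$ atoms, each of mass at most $(\log n)^C2^{-(s-\e_n)i}$.
\end{definition}

It matters that the loss here is a power of $\log n$, rather than of $n$.

\begin{lemma}\label{lem:discrete}
If Theorem \ref{thm:main}{\rm(b)} fails for $s,t,\eta$, then there is a thin sequence whose profile satisfies $h(j)\ge tj$ for all $j$, and $f(1,0,1)\le s+\tau$.
\end{lemma}
\begin{proof}
Fix a small $\e>0$ and a set $E$ satisfying (b) with $\hdim E<s+\tau+\e$. By countable stability and an affine change of coordinates, there are $\kappa>0$ and $\Omega\subset[0,1)^2$ with $\mathcal H_\infty^{t-\e}(\Omega)>\kappa$ and the following property. Each $\ell\in\Omega$ has a set $S_\ell\subset[0,1)$ of abscissas of points of $E\cap\ell$ with
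\[
\mathcal H^{s-\e}_\infty(S_\ell)>\kappa,\qquad |S_\ell|_{2^{-i}}\le\kappa^{-1}2^{\rho i}\quad\text{for all }i.
\]

Cover $E$ by very small dyadic squares whose side lengths $r_m$ satisfy $\sum r_m^{s+\tau+\e}\le1$. Put $n_q=\lceil(1+\e)^q\rceil$, and let $E_q$ be the union of the squares with side in $(2^{-n_{q+1}},2^{-n_q}]$. Apply subadditivity of content twice. We get a large $q$, and a set of lines of content at least $q^{-2}$, such that for each of these lines the part of $S_\ell$ covered by $E_q$ has content at least $q^{-2}$.

Let $n=n_q$, so that $q=O_\e(\log n)$. Take a Frostman measure on these lines, and one on each of these parts of $S_\ell$. Together they define a configuration whose points lie in at most $2^{(s+\tau+O(\e))n}$ squares of side $2^{-n}$. All constants are at most $(\log n)^3$ once $n$ is large in terms of $\e$.

Now let $\e\to0$ and condition on events $G$ as in Lemma \ref{lem:profile}(i). To keep the sequence thin, also discard the lines with $\PP(G|\ell)<\PP(G)/2$. This loses at most half of $G$.
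\end{proof}

\begin{lemma}\label{lem:thin}
Let $(\mu_n)$ be thin and $\lfloor\sqrt{\log n}\rfloor\le L\le n$. Let $\nu_n$ be either $\mu_n$, or $\mu_n$ conditioned on a dyadic square of lines and rescaled. Suppose that $\nu_n$, conditioned on an event of probability $2^{-o(L)}$, has a profile at scale $2^{-L}$. Then this profile satisfies
\begin{equation}\label{eq:thin}
g(q)-g(p)\ge sq-\rho p\qquad(0\le p\le q\le1).
\end{equation}
\end{lemma}
\begin{proof}
For the conditioned measure,
\[
L(g(q)-g(p))+o(L)=\sH([x]_{qL}\,|\,[x]_{pL},[a]_L,[b]_L)\ge\sH([x]_{qL}|\ell)-\sH([x]_{pL}|\ell).
\]
Since $\log\log n=o(L)$, the last entropy is at most $\rho pL+o(L)$. The one before it is at least $sqL-o(L)$, by Lemma \ref{lem:info}(iv).
\end{proof}

\subsection{Differentiating a profile}

Let $T=\{(i,j):i,j>0,\ i+j<1\}$ and $F(i,j)=f(i,j,i+j)$. For a profile $f$ and $(i,j)\in T$, define
\begin{align*}
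X(i,j)&=\sup\{\partial_if(i,j',k'):j',k'\in\mathbb Q\cap[0,1],\ i+j<k'<i+j'\},\\
A(i,j)&=\sup\{\partial_jf(i',j,k'):i',k'\in\mathbb Q\cap[0,1],\ i+j<k'<i'+j\}.
\end{align*}
These make sense for almost every $i$ and almost every $j$, respectively. The function $X$ is nonincreasing in $j$, with $X(i,j)\ge g'(i)$. The function $A$ is nonincreasing in $i$, with $A(i,j)\ge\gamma'(j)$. For $0<j<k\le1$ put
\[
A_k(j)=\lim_{i\uparrow k-j}A(i,j),\qquad W(k)=h(k)-\int_0^kA_k,\qquad W(0)=0.
\]

\begin{prop}\label{prop:diff}
The function $W$ is nondecreasing and left-continuous, and $f(1,0,1)\ge g(1)+W(1)$. There is a function $Y$ such that, almost everywhere on $T$,
\[
\partial_iF=X+Y,\qquad\partial_jF=A+Y,\qquad W'(i+j)\ge Y\ge X\oplus A.
\]
\end{prop}
\begin{proof}
For almost every $(i,j)\in T$, the function $F$ is differentiable at $(i,j)$, the function $X(i,\cdot)$ is continuous at $j$, and $A(\cdot,j)$ is continuous at $i$. Fix such a point and let $v_0=(i,j,i+j)$.

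Given $\e>0$, there are rational pairs $(j^\pm,k^\pm)$ with
\[
j^-<j<j^+,\qquad k^-<i+j<k^+,\qquad k^\pm<i+j^\pm,
\]
such that $\partial_if(i,j^+,k^+)>X(i,j)-\e$ and $\partial_if(i,j^-,k^-)<X(i,j)+\e$. By \eqref{eq:submod}, an increment of $f$ in the first variable near $v_0$ lies between the corresponding increments at $(j^+,k^+)$ and at $(j^-,k^-)$. So, within distance $r$ of $v_0$, it equals $X(i,j)$ times the displacement, up to $o(r)$. The same holds for $A$ and the second variable.

Each point of $D$ near $v_0$ can be moved to the face $k=i+j$ by changing the first variable, and $F$ is differentiable at $(i,j)$. Hence $f$ is differentiable at $v_0$ within $D$, with gradient $(X,A,Y)$ for some $Y$. The linear function with this gradient is a profile by Lemma \ref{lem:profile}(ii),(iii). Thus $Y\ge X\oplus A$ by Corollary \ref{cor:linear}.

Left-continuity of $W$ follows from dominated convergence. For almost every $k$, integrating $\partial_iF-\partial_jF=X-A$ along the segment $i+j=k$ gives
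\[
W(k)=F(k-j,j)-\int_0^{k-j}X(i,k-i)\,di-\int_0^jA_k\qquad(0\le j\le k).
\]
Taking $j=0$ and letting $k\to1$, we get $f(1,0,1)\ge g(1)+W(1)$. Now let $k<k'$ be two such values. By the monotonicity of $X$ and $A$, for almost every $j<k$,
\[
W(k')-W(k)\ge\int_{k-j}^{k'-j}(\partial_iF-X)(i,j)\,di=\int_k^{k'}Y(r-j,j)\,dr .
\]
The remaining claims follow by letting $k,k'$ range over a countable dense set.
\end{proof}

\subsection{Equality in Mann's theorem}

A triple of measurable functions $\f_1,\f_2,\f_3$ with values in $[0,1]$ is \emph{admissible on $[0,\lambda]$} if, for almost all $r_m\ge0$ with $r_1+r_2+r_3=\lambda$, either some $\f_m(r_m)$ vanishes or $\sum\f_m(r_m)\le1$. Write
\[
\Phi_m(r)=\int_0^r\f_m,\qquad(\f_1\star\f_2)(k)=\operatorname*{ess\,sup}_{0<r<k}\f_1(r)\oplus\f_2(k-r).
\]
Admissibility is equivalent to $\f_3(\lambda-k)\le1-(\f_1\star\f_2)(k)$ for almost every $k$. The next lemma is a weighted form of Theorem \ref{thm:dyson}; see \cite{Nathanson} for a version with measurable sets.

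\begin{lemma}\label{lem:mann}
Let the triple be admissible on $[0,\lambda]$. Suppose that $0<\e<\lambda_m$ and $\int_\e^{\lambda_m}\f_m>0$ for $m=1,2,3$, where $\sum\lambda_m<\lambda$. Then $\sum\Phi_m(r)\le r$ for some $r\in[\e,\lambda]$.

In particular, if all the $\Phi_m$ are positive on $(0,\lambda]$, then $\sum\Phi_m(r)\le r$ for some $r\in(0,\lambda]$.
\end{lemma}
\begin{proof}
Take $\lambda=1$, and suppose that $\sum\Phi_m(r)\ge r+\kappa$ on $[\e,1]$, with $\kappa>0$. By Lusin's theorem there are compact sets $K_m\subset(0,1)$, meeting $(\e,\lambda_m)$, such that $\f_m|_{K_m}$ is positive and continuous, $\f_m$ is approximately continuous at each point of $K_m$, and $\int_{K_m^c}\f_m<\kappa/20$. Then $\sum\f_m(r_m)\le1$ for \emph{all} $r_m\in K_m$ with sum $1$.

Fix a positive $\kappa'<\kappa/40$ below the minimum of each $\f_m|_{K_m}$. By compactness, if $N$ is large then $\sum\f_m(r_m)<1+\kappa'$ whenever $r_m\in K_m$ and $|\sum r_m-1|\le3/N$. For a large integer $Q$, let $\cA_m$ consist of the integers $pQ+q$ such that
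\[
0\le q<(\f_m(r)-\kappa')Q\quad\text{for some }r\in K_m\cap[p/N,(p+1)/N).
\]
Then $\cA_1+\cA_2+\cA_3$ misses $[NQ-4,NQ-1]$. Indeed, a sum in this range would have $N-3\le\sum p_m\le N-1$, and so $Q-4\le\sum q_m<(1-2\kappa')Q$.

The function $\sum_m|\cA_m\cap[0,r)|-r$, defined for integers $0\le r\le NQ$, vanishes at $0$ and is positive for $r\ge\e NQ$. Let $r_0<\e NQ$ be a point where it is least. Let $b_m$ be the first element of $\cA_m$ that is at least $r_0$, so that $b_m\le\lambda_mNQ$. The sets $\cA_m'=(\cA_m-b_m)\cap[0,\infty)$ contain $0$, and $\sum|\cA_m'\cap[0,r)|\ge r$ for $r\le NQ-r_0$.

Let $\cB_m=\cA_m'+\{0,1\}$. Either $\cA_m'$ contains $0,\dots,r$, or $|\cB_m\cap[1,r]|\ge|\cA'_m\cap[0,r]|$. Thus Theorem \ref{thm:dyson} applies and gives $NQ-1-\sum b_m\in\cB_1+\cB_2+\cB_3$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:convex}
Suppose that $\Phi_1(r)\ge s_1r$ on $[0,\lambda]$, with $s_1>0$. Suppose also that the greatest convex minorant $\psi$ of $\Phi_2$ on $[0,\lambda]$ is positive on $(0,\lambda]$. Then
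\[
\int_0^r\f_1\star\f_2\ge\int_0^r\min\{1,s_1+\psi'\}\qquad(r\le\lambda).
\]
In particular, if $\Phi_2(r)\ge s_2r$ on $[0,\lambda]$ with $s_2>0$, the left side is at least $\min\{1,s_1+s_2\}r$.
\end{lemma}
\begin{proof}
If not, then for some $\vartheta\in(0,1)$ the function $\int_0^k(\f_1\star\f_2-\vartheta\min\{1,s_1+\psi'\})$ has a negative minimum, at some $k>0$. Put $\kappa=\vartheta\min\{1,s_1+\psi'(k-)\}$. Then $\int_{k-r}^k\f_1\star\f_2\le\kappa r$ for $r\le k$.

Choose $0<p<\psi'(k-)$ with $s_1+p>\kappa$, and let $j$ minimize $\Phi_2(j)-pj$ on $[0,\lambda]$. It also minimizes $\psi(j)-pj$, so $j<k$. The functions $\f_1$, $\f_2(j+\cdot)$ and $1-(\f_1\star\f_2)(k-\cdot)$ are admissible on $[0,k-j]$. Their integrals over $[0,r]$ are at least $s_1r$, $pr$ and $(1-\kappa)r$. This contradicts Lemma \ref{lem:mann}.
\end{proof}

\begin{prop}\label{prop:equality}
Let $s_1,s_2,s_3>0$ have sum $1$. Let the triple be admissible on $[0,1]$, with $\Phi_m(r)\ge s_mr$ for all $r$ and $m$. Then, up to null sets, either $\f_m=s_m$ for all $m$, or there is an integer $N\ge1$ such that each $\f_m$ is the indicator function of $[0,s_m/N]+N^{-1}\Z$.
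\end{prop}
\begin{proof}
Let $e_m(r)=\Phi_m(r)-s_mr\ge0$. By Lemma \ref{lem:convex}, $\Phi_3(1)\le1-\int_0^1\f_1\star\f_2\le s_3$. By symmetry, $e_m(1)=0$ for all $m$. Admissibility now gives
\begin{equation}\label{eq:end}
e_3(1-d)\ge\int_0^d(\f_1\star\f_2-s_1-s_2),
\end{equation}
and the same with the indices permuted.

\emph{Step 1: reduction to one period.} Let $K_m=\{e_m=0\}$. If $p\in K_3$ and $p<1$, then $(\f_1,\f_2,\f_3(p+\cdot))$ satisfies our hypotheses on $[0,1-p]$. Hence $1-p\in K_1\cap K_2$. By symmetry, the three sets $K_m$ coincide with one set $K$, which is invariant under $p\mapsto1-p$.

Apply this to the shorter triples. We find that $q-r\in K$ whenever $r\le q$ both lie in $K$. Since $K$ is closed, it is either $[0,1]$ or $N^{-1}\Z\cap[0,1]$ for some $N$. In the first case we are done. In the second, it suffices to treat the triples $(\f_m(p_m+\cdot))_m$ on $[0,1/N]$, where $p_m\in K$ and $\sum p_m=1-1/N$. So we may assume that every $e_m$ is positive on $(0,1)$, and we have to show that $\f_m=1_{[0,s_m]}$.

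If $\Phi_3(p)<s_3$, then Lemma \ref{lem:mann} applies to $(\f_1,\f_2,\f_3(p+\cdot))$. It gives $r\in(0,1-p]$ with
\begin{equation}\label{eq:shift}
e_1(r)+e_2(r)+e_3(p+r)\le e_3(p).
\end{equation}

\emph{Step 2: the endpoints.} For small $p$, the number $\e$ in Lemma \ref{lem:mann} can be chosen independently of $p$. Therefore $d=1-r\ge p$ tends to $0$ with $p$. By \eqref{eq:end},
\begin{equation}\label{eq:two}
e_3(p)\ge\int_0^d(\f_2\star\f_3-s_2-s_3)+\int_0^d(\f_1\star\f_3-s_1-s_3).
\end{equation}
Let $\kappa=\liminf_{p\to0}e_3(p)/p$, so that $0\le\kappa\le s_1+s_2$.

Suppose that $\kappa=0$, and let $\psi$ be the greatest convex minorant of $e_3$ on $[0,1/2]$. It is positive on $(0,1/2]$ and $\psi'(0+)=0$, so it is not linear near $0$. Hence $e_3(p)=\psi(p)$ for arbitrarily small $p>0$. For these $p$, Lemma \ref{lem:convex} and \eqref{eq:two} give $\psi(p)\ge2\psi(d)\ge2\psi(p)$, which is impossible.

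Thus $\kappa>0$. Applying Lemma \ref{lem:convex} on short intervals, we deduce from \eqref{eq:two} that $\kappa\ge\min\{\kappa,s_1\}+\min\{\kappa,s_2\}$. This forces $\kappa=s_1+s_2$. By symmetry, $\Phi_m(r)/r\to1$ as $r\to0$ for each $m$.

In particular $\Phi_1(k)+\Phi_2(k)>k$ for small $k$, so $\f_1\star\f_2=1$ near $0$. Hence $\f_3$ vanishes near $1$, and likewise $\f_1$ and $\f_2$. Now \eqref{eq:shift} gives $e_3(p)\ge(s_1+s_2)d\ge(1-s_3)p$ for small $p$. So $\f_3=1$ near $0$, and the same is true of $\f_1$ and $\f_2$.

\emph{Step 3: the interior.} Let $u_m=\max\{r:\Phi_m(r)=r\}$ and $v_m=\min\{r:\Phi_m(r)=s_m\}$. Then $0<u_m\le s_m\le v_m<1$, and we need $u_m=v_m$. Suppose that this fails for some $m$. Let $e_*>0$ be the least value of $e_m$ on $[u_m,v_m]$ over all such $m$, attained for $m=3$, say. Let $\kappa'>0$ be a lower bound for $e_1$ and $e_2$ on $[u_1,1-u_3]$.

Choose $p\in(u_3,v_3)$ with $e_3(p)<e_*+\kappa'$, and take $r$ as in \eqref{eq:shift}. That inequality implies $\Phi_1(r)+\Phi_2(r)\le r$, so $r>\max\{u_1,u_2\}$. If $r<v_1$ or $r<v_2$, then $e_1(r)+e_2(r)\ge e_*+\kappa'$. Otherwise,
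\[
e_1(r)+e_2(r)=(s_1+s_2)(1-r)\ge(1-s_3)p>e_3(p).
\]
Both cases contradict \eqref{eq:shift}.
\end{proof}

\subsection{Extremal profiles}

\begin{theorem}\label{thm:extremal}
Let $0<s<t<2-s$. Let $f$ be a profile with $g(i)\ge si$ and $h(j)\ge tj$ for all $i,j$, and with $f(1,0,1)\le(3s+t)/2$. Then one of the following holds:
\begin{enumerate}[\rm(i)]
\item $g'$ is the indicator function of $[0,s/N]+N^{-1}\Z$ for some integer $N\ge1$;
\item $g(i)=si$, and $(X,A,Y)=(s,\sigma,\tau)$ almost everywhere.
\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition \ref{prop:diff}, for any $0\le j<k\le1$ the triple
\begin{equation}\label{eq:triple}
g',\qquad A_k(j+\cdot),\qquad(1-W'(k-\cdot))_+
\end{equation}
is admissible on $[0,k-j]$. Given $k$, we take $j$ to be the least minimizer of $\int_0^jA_k-\sigma j$ on $[0,k]$. The second function then has integral at least $\sigma r$ over $[0,r]$.

We claim that $W(k)\ge\tau k$ for all $k$. If not, then for some $\tau'<\tau$ the lower semicontinuous function $W(k)-\tau'k$ has a negative minimum, at some $k$. There $\int_0^kA_k=h(k)-W(k)>\sigma k$, so $j<k$. The third function in \eqref{eq:triple} has integral at least $(1-\tau')r$ over $[0,r]$. As $s+\sigma+1-\tau'>1$, this contradicts Lemma \ref{lem:mann}.

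Since $W(1)\le f(1,0,1)-g(1)\le\tau$, we have $W(1)-W(1-r)\le\tau r$ and $\int_0^1A_1\ge\sigma$. So for $k=1$ we again have $j<1$, and Proposition \ref{prop:equality} applies to \eqref{eq:triple} on $[0,1-j]$, with densities $s,\sigma,\zeta$. In particular $\int_j^1A_1=\sigma(1-j)$. The minimum defining $j$ is therefore $\int_0^1A_1-\sigma\ge0$, and so $j=0$.

Thus either (i) holds, or $g'=s$, $A_1=\sigma$ and $W'=\tau$. In the latter case $X\ge s$, $A\ge\sigma$ and $X\oplus A\le Y\le\tau$, which gives (ii).
\end{proof}

\section{The proof of Theorem \ref{thm:main}}

\subsection{Strategy}

A thin sequence cannot satisfy alternative (i) of Theorem \ref{thm:extremal}, so a counterexample has a linear profile. To rule this out we look at the binary digits of a typical point and line, in blocks of length about $\sqrt{\log n}$.

Suppose that $x$ is random near digit $i$ and the slope is random near digit $j$. We show that the ordinate is then fully random just before digit $i+j$. Consequently, the random digits of $x$ and of the slope form two sets of densities $s$ and $\sigma$ whose sumset has density only $s+\sigma$. By the inverse to Kneser's inequality, the second set is a periodic union of intervals. Rescaling one period gives a new profile in which the slopes branch fully on an initial interval of scales, and this turns out to be incompatible with thinness.

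\subsection{Setup}

Suppose that Theorem \ref{thm:main}(b) fails, and take the sequence given by Lemma \ref{lem:discrete}. By \eqref{eq:thin} we have $g(i)\ge si$ and $g(1/N)>g(s/N)$ for all $N$. So alternative (ii) of Theorem \ref{thm:extremal} holds, and $F(i,j)=(s+\tau)i+tj$.

For rational $1/2\le j\le k\le3/4$ and almost every $i\in(k-j,1/4)$, we have
\[
s=g'(i)\le\partial_if(i,j,k)\le X(i,j_1)=s
\]
for almost every small $j_1>0$. Hence $f(i,j,k)=si+\sigma j+\tau k$ in this region. Apply Lemma \ref{lem:profile}(iii) with $v_0=(0,\frac12,\frac12)$ and $r=\frac14$, and rename $n$. We obtain a thin sequence with
\[
f(i,j,k)=si+\sigma j+\tau k\qquad\text{whenever }j\le k.
\]
We fix this sequence for the rest of the section. We may assume that $x=[x]_n$, and we put $y=[ax+b]_n$. From now on $i,j,k$ denote digit positions between $0$ and $n$.

With high probability, for all $m\le n$,
\begin{equation}\label{eq:rates}
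\begin{aligned}
\sJ([x]_m|\ell)&=sm+o(n),&\sJ([a]_m|x,y)&=\sigma m+o(n),\\
\sJ([y]_m|x)&=\tau m+o(n),&\sJ([a]_m,[b]_m)&=tm+o(n).
\end{aligned}
\end{equation}
In the first formula, the lower bound comes from thinness. The upper bound comes from Lemma \ref{lem:info}(ii) and the value of $f(\cdot,0,0)$. The other formulas are read off from the profile. They hold for all $m$ at once because the left sides are monotone in $m$.

Let $R=\lfloor\sqrt{\log n}\rfloor$, and define random variables with values in $[0,1]$ by
\begin{align*}
\xi_i&=\min\{1,\ \sJ([x]_{i+R}\,|\,\ell,[x]_i)/R\},\\
\alpha_j&=\min\{1,\ \sJ([a]_{j+R}\,|\,x,y,[a]_j)/R\},\\
z_k&=\big(1-\sJ([y]_k\,|\,x,[y]_{k-R})/R\big)_+ .
\end{align*}
By Lemma \ref{lem:info}(i), truncating at $1$ changes each expectation by $O(1/R)$. Without truncation the sums telescope. So \eqref{eq:rates} shows that with high probability, for all intervals $I\subset[0,2n/3]$,
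\begin{equation}\label{eq:dens}
\sum_I\xi_i\ge s|I|-o(n),\quad\sum_I\alpha_j\ge\sigma|I|-o(n),\quad\sum_Iz_k\ge\zeta|I|-o(n).
\end{equation}

\subsection{The commutator argument}\label{sec:comm}

\begin{prop}\label{prop:comm}
$\EE\sum_{i,j\le n/3}\xi_i\alpha_jz_{i+j}=o(n^2)$.
\end{prop}
\begin{proof}
Let $M=8R$, and let $\theta$ be uniform on $[0,1)$ and independent of $(x,a,b)$. Consider $i,j\le n/3$ with $k=i+j\ge M$. Put
\begin{gather*}
U=[2^i(x-[x]_i)]_M,\qquad V=[2^j(a-[a]_j)]_M,\\
\beta=a[x]_i+b+\theta,\qquad\beta'=y-[a]_j(x-[x]_i)+\theta,\\
\cZ=(\theta,[x]_i,[a]_j,[\beta]_{k-M}),\qquad\cZ'=(\theta,[x]_i,[a]_j,[\beta']_{k-M}).
\end{gather*}
The variables $B=2^k\beta$ and $B'=2^k\beta'$ satisfy
\begin{equation}\label{eq:BB}
B'=B+UV+O(2^{-M}).
\end{equation}
Because of the random shift, $\PP(\cZ\ne\cZ')=O(2^{-M})$.

\emph{Step 1: near independence.} We claim that for all but $o(n^2)$ pairs $(i,j)$,
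\begin{gather}
\sI(U;V,[B]_M\,|\,\cZ)\le2^{-2M},\qquad\sI(V;U,[B']_M\,|\,\cZ')\le2^{-2M},\label{eq:ind}\\
\sI(x;[\beta]_k\,|\,\cZ,[\beta]_{k-R})=o(R).\label{eq:addx}
\end{gather}

Fix $i$, and write $\cZ_j$ for $\cZ$. These variables generate increasing $\sigma$-algebras, and $\cZ_{j+2M}$ determines $V$ and $[B]_M$. So the first quantity in \eqref{eq:ind} is at most $\sH(U|\cZ_j)-\sH(U|\cZ_{j+2M})$, and its sum over $j$ is at most $2M^2$. Since $M^22^{2M}=o(n)$, the first claim follows.

For the second, fix $j$ and replace $\theta$ by $\theta+[a]_j[x]_i\bmod1$, which is again uniform and independent of $(x,a,b)$. Up to a known integer, this turns $\beta'$ into $y-[a]_jx+\theta$, which does not depend on $i$. The same telescoping argument now applies in $i$.

Finally, fix $i$ again. Since $\beta$ is a function of $(\theta,\ell,[x]_i)$, the sum over $j$ of the left side of \eqref{eq:addx} is at most
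\[
R\big(\sH(x|[x]_i)-\sH(x|\ell,[x]_i)\big)\le R\big(\sH(x)-\sH(x|\ell)\big)=o(Rn).
\]
This proves the claim. Fix a pair $(i,j)$ satisfying \eqref{eq:ind} and \eqref{eq:addx}.

\emph{Step 2: near invariance.} For a signed measure $\nu$ on $\R$, let $\|\nu\|$ be the supremum of $\int\phi\,d\nu$ over $1$-Lipschitz functions with $|\phi|\le1$. Let $\nu^w$ be the translate of $\nu$ by $w$. Let $\nu_V$ and $\nu_{U,V}$ be the laws of $B$ given $(\cZ,V)$ and given $(\cZ,U,V)$. Let $\nu'_U$ be the law of $B'$ given $(\cZ,U)$.

We use Pinsker's inequality and \eqref{eq:ind}. Up to an error $O(2^{-M})$ in total variation, $U$ is independent of $(V,[B]_M)$ given $\cZ$, and $V$ is independent of $(U,[B']_M)$ given $\cZ'$. In the second statement we may replace $\cZ'$ by $\cZ$, at a further cost $O(2^{-M})$. Together with \eqref{eq:BB}, this shows that both $\EE\|\nu_{U,V}-\nu_V\|$ and $\EE\|\nu_{U,V}^{UV}-\nu'_U\|$ are $O(2^{-M})$. Hence
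\[
\EE\|\nu_V^{UV}-\nu'_U\|=O(2^{-M}).
\]

Given $\cZ$, let $U'$ and $V'$ be independent copies of $U$ and $V$, independent also of each other. Since $U$ and $V$ are nearly independent given $\cZ$, the last estimate holds for each of the pairs $(U,V)$, $(U,V')$, $(U',V)$ and $(U',V')$. Eliminating $\nu'_U$ and $\nu'_{U'}$, we see that both $\nu_V^{U(V-V')}$ and $\nu_V^{U'(V-V')}$ are close to $\nu_{V'}$. Therefore
\begin{equation}\label{eq:inv}
\EE\|\nu_V^{(U-U')(V-V')}-\nu_V\|=O(2^{-M}).
\end{equation}

\emph{Step 3: the translation is not too small.} Fix $\kappa>0$ and let $G=\{\xi_i\ge\kappa,\ \alpha_j\ge\kappa\}$. In the rest of the proof, statements about $G$ hold outside an event of probability $o(1)$.

The variable $\cZ$ is a function of $(\theta,\ell,[x]_i)$, and it takes $O(1)$ values given $(\theta,x,y,[a]_j)$. By Lemma \ref{lem:info}(i),(ii), both $\sJ([U]_R|\cZ)$ and $\sJ([V]_R|\cZ)$ are at least $\kappa R/2$ on $G$.

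Call a value of $U$ \emph{central} if $|U'-U|<2^{-R}$ with conditional probability greater than $1/2$. Given $\cZ$, any two central values are at distance less than $2^{1-R}$, so they account for at most three values of $[U]_R$. Hence $U$ is not central on $G$. The same is true of $V$.

Thus on $G$, given $(\cZ,U,V)$, we have $|U-U'||V-V'|\ge2^{-2R}$ with probability at least $1/4$. By \eqref{eq:inv} and Markov's inequality, on $G$ the measure $\nu=\nu_V$ has the following property:
\begin{equation}\label{eq:smooth}
\|\nu^w-\nu\|\le4\cdot2^{-4R}\quad\text{for some }w\in[2^{-2R},1].
\end{equation}

\emph{Step 4: uniformity.} Let $\nu$ be a probability measure satisfying \eqref{eq:smooth}. Let $\bar\nu$ be the average of $\nu^{mw}$ over the integers $0\le m<2^R/w$. Then $\|\bar\nu-\nu\|=O(2^{-R})$.

For an interval $I=[p,p+1)$ with $p\in\Z$, let $I^+=[p-1,p+2)$. Let $I^*$ be the dyadic interval of length $2^R$ containing $I$, and let $5I^*$ be its concentric dilate. Then $\bar\nu(I^+)\le4\cdot2^{-R}\nu(5I^*)$. Let $S$ be the union of the intervals $I$ with $\nu(I)>8\cdot2^{-R}\nu(5I^*)$. Testing against $(1-\operatorname{dist}(\cdot,S))_+$ gives $\nu(S)\le\nu(S)/2+O(2^{-R})$. Moreover, the intervals $I^*$ with $\nu(5I^*)>R\nu(I^*)$ have total mass at most $5/R$. So $\nu(I)\le8R\,2^{-R}\nu(I^*)$ outside a set of $\nu$-measure $o(1)$.

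Property \eqref{eq:smooth} depends only on $(\cZ,V)$, and $B$ has law $\nu_V$ given these variables. Hence, on $G$,
\[
\sJ([\beta]_k\,|\,\cZ,V,[\beta]_{k-R})\ge R-o(R).
\]
By Lemma \ref{lem:info}(ii) we may remove $V$ from the conditioning. By the same lemma and \eqref{eq:addx}, we may then add $x$. Given $(\theta,x,[a]_j)$, the difference $\beta-y$ is known up to $O(2^{-k})$, so Lemma \ref{lem:info}(iii) lets us replace $\beta$ by $y$. Finally we remove $\theta$ and $[a]_j$ from the conditioning. The result is that $z_k=o(1)$ on $G$.

Thus $\EE\,\xi_i\alpha_jz_k\le\kappa+o(1)$, and $\kappa$ was arbitrary.
\end{proof}

\subsection{Periodicity}

\begin{lemma}\label{lem:period}
For each small $\e>0$ there are $c_0,\kappa>0$ such that the following holds. Let $\xi,\alpha:[0,1]\to[0,1]$ and $z:[0,2]\to[0,1]$ be measurable. Suppose that their integrals over any interval $I$ of the domain are at least $s|I|-\kappa$, $\sigma|I|-\kappa$ and $\zeta|I|-\kappa$, and that
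\[
\iint\xi(i)\alpha(j)z(i+j)\,di\,dj\le\kappa .
\]
Then there are an interval $I\subset[0,1]$ with $|I|\ge c_0$, and a set $\cP=j_0+[0,\sigma\lambda]+\lambda\Z$ with $0<\lambda\le\e|I|$, such that $\int_I|\alpha-1_{\cP}|\le\e|I|$.
\end{lemma}
\begin{proof}
Let $\omega$ be small in terms of $\e$. We choose $c_0$ in terms of $\omega$, and then $\kappa$ small in terms of both. Extend the functions by zero, and put $\Lambda(p)=\iint\xi(i)\alpha(j)z(i+j-p)$. By Plancherel's theorem,
\[
|\Lambda(p)-\Lambda(0)|\le\int|\hat\xi(r)\hat\alpha(r)\hat z(r)|\,|e^{2\pi\sqrt{-1}\,pr}-1|\,dr .
\]
The function $\hat z$ has bounded $L^2$ norm and bounded Lipschitz constant. So $\{|\hat z|>\omega^6\}$ is covered by $O_\omega(1)$ unit intervals. By Dirichlet's pigeonhole argument, there is $p\in[c_0,\omega^6]$ such that the last factor in the integrand is $O(\omega^6)$ on these intervals. Then $\Lambda(p)=O(\omega^6)$.

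Consider the pairs of intervals $I_1=[m_1p,(m_1+1)p)$ and $I_2=[m_2p,(m_2+1)p)$ in $[0,1]$, with $m_1,m_2\in\Z$. Put $I_3=I_2+m_1p$. We view $\xi|_{I_1}$, $\alpha|_{I_2}$ and $z|_{I_3}$ as functions on the circle $\R/p\Z$, with normalized measure. The representative of $i+j$ in $I_3$ is $i+j$ or $i+j-p$. Since $\Lambda(0)+\Lambda(p)=O(\omega^6)$, some pair satisfies $\int(\xi*\alpha)z=O(\omega^6)$ on the circle.

Let $S_1,S_2,S_3$ be the subsets of the circle where $\xi,\alpha,z$ are at least $\omega$. Their measures are at least $s-2\omega$, $\sigma-2\omega$ and $\zeta-2\omega$, and $\int_{S_3}1_{S_1}*1_{S_2}=O(\omega^3)$. Hence $|S_1+_\omega S_2|\le\tau+O(\omega)$.

Theorem \ref{thm:tao}(i) gives $|S_1|+|S_2|\le\tau+O(\sqrt\omega)$. Therefore $|S_2|=\sigma+O(\sqrt\omega)$ and $\int|\alpha-1_{S_2}|=O(\sqrt\omega)$. Theorem \ref{thm:tao}(ii), with $\delta$ a large multiple of $\omega$, now provides $\cP$, with $I=I_2$ and $\lambda=p/m$ for some integer $m\ge1$.

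The set $I\setminus\cP$ consists of at most $m+1$ intervals. So
\[
\e|I|\ge\int_{I\setminus\cP}\alpha\ge\sigma(1-\sigma)|I|-(m+1)\kappa .
\]
For $\e<\sigma(1-\sigma)/2$ and small $\kappa$, this forces $m\ge1/\e$.
\end{proof}

\subsection{Rescaling one period}

For integers $j\ge0$ and $L\le n-j$, let $G(j,L,\e)$ be the event that
\begin{align}
\sJ([a]_{j+\sigma L}\,|\,x,y,[a]_j)&\ge(\sigma-\e)L,\label{eq:G1}\\
\sJ([a]_{j+L},[b]_{j+L}\,|\,[a]_j,[b]_j)&\le(t+\e)L.\label{eq:G2}
\end{align}

\begin{lemma}\label{lem:window}
There is $\e_0\in(0,1)$ such that $\PP(G(j,L,\e_0))\le2^{-\e_0L}$ for all large $n$, all $L\ge R$ and all $j$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of such events $G$, with $\e\to0$ and $\PP(G)\ge2^{-\e L}$. The square $Q=([a]_j,[b]_j)$ takes $O(1)$ values given $(x,y,[a]_j)$. By Lemma \ref{lem:info}(i), after removing at most half of $G$ we have
\[
\sJ([a]_{j+\sigma L}\,|\,x,y,Q)\ge\sigma L-o(L)\quad\text{on }G.
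\]
Condition on a value of $Q$ with $\PP(G|Q)\ge\PP(G)$, and rescale this square. Then condition on $G$, and apply Lemma \ref{lem:profile}(i) to obtain a profile at scale $2^{-L}$. In the rest of this proof, $g,h,\gamma,W$ refer to this profile.

By \eqref{eq:G2}, $h(1)\le t$. The pair $(x,y)$ determines the rescaled $(1,0,1)$-cell up to $O(1)$ possibilities, so Lemma \ref{lem:info}(iv) gives $\gamma(\sigma)\ge\sigma$. Thus $\gamma'=1$ on $[0,\sigma]$. Also, $g$ satisfies \eqref{eq:thin}, by Lemma \ref{lem:thin}.

Since $A_1\ge\gamma'$, we have $W(1)\le t-\sigma=\tau$. By Proposition \ref{prop:diff}, $W'(i+j)\ge g'(i)\oplus\gamma'(j)$ almost everywhere. So $W'\ge1$ almost everywhere on
\[
\cY=\{k\in(0,1]:g(k)>g((k-\sigma)_+)\}.
\]
Hence $|\cY|\le\tau<1$.

The set $\cY$ is relatively open. It contains $(0,\sigma]$, as well as every point where $g'>0$. Let $k_0>\sigma$ be the first point of $(0,1]\setminus\cY$, so that $g(k_0)=g(k_0-\sigma)$. By \eqref{eq:thin},
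\[
|\cY|\ge k_0+g(1)-g(k_0-\sigma)\ge k_0+s-\rho(k_0-\sigma)=\tau+(1-\rho)(k_0-\sigma)>\tau .
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal N$ be the number of $j$ for which $G(j,L,\e_0)$ occurs for some $L\ge R$. By Lemma \ref{lem:window}, $\EE\mathcal N=o(n)$.

Extend $\xi,\alpha,z$ to step functions of a real variable. For an integer $r\le R/4$, the difference $R|\alpha_{j+r}-\alpha_j|$ is at most the larger of the informations of two blocks of $r$ digits. So Lemma \ref{lem:info}(i) gives $\PP(|\alpha_{j+r}-\alpha_j|\ge1/2)=o(1)$, uniformly in $j$ and $r$.

Using also Proposition \ref{prop:comm}, we can fix for each $n$ an outcome such that:
\begin{itemize}
\item \eqref{eq:rates} and \eqref{eq:dens} hold, and $\mathcal N=o(n)$;
\item $\sum_{i,j\le n/3}\xi_i\alpha_j(z_{i+j}+z_{i+j+1})=o(n^2)$;
\item $|\alpha(j+r)-\alpha(j)|<1/2$ for all $(j,r)\in[0,n/3]\times[0,R/5]$ outside a set of measure $o(nR)$.
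\end{itemize}
For the term $z_{i+j+1}$ in the second item, note that $\EE|\alpha_{j+1}-\alpha_j|=O(1/R)$.

Let $\e$ be small in terms of $\e_0$, and apply Lemma \ref{lem:period} after rescaling by $n/3$. We get an interval $I\subset[0,n/3]$ with $|I|\ge c_0n/3$, and a set $\cP$ of period $\lambda\le\e|I|$, such that $\int_I|\alpha-1_{\cP}|\le\e|I|$.

By the third item, the mean of $|1_{\cP}(j+r)-1_{\cP}(j)|$ over $I\times[0,R/5]$ is $O(\e)$. On the other hand, this mean is $\gtrsim\min\{1,R/\lambda\}$. Hence $R=O(\e\lambda)$, and $L=\lfloor\lambda\rfloor\ge R$.

Choose $m\ge|I|/(2\lambda)$ consecutive periods $[j_l,j_l+\lambda)$ in $I$, with $j_l\in j_0+\lambda\Z$. For all but $O(\sqrt\e\,m)$ of them, $\int_{j_l}^{j_l+\sigma\lambda}(1-\alpha)\le\sqrt\e\,\lambda$. Fix an integer $r\in[0,\e\lambda]$. For such a period, $j=\lceil j_l\rceil+r$ satisfies
\[
\sJ([a]_{j+\sigma L}\,|\,x,y,[a]_j)\ge\sum_{j\le j'\le j+\sigma L-R}\alpha_{j'}\ge(\sigma-O(\sqrt\e))L,
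\]
because each digit lies in at most $R$ of the blocks $(j',j'+R]$. So \eqref{eq:G1} holds with $\e_0$.

For fixed $r$, the $m$ windows $(j,j+L]$ are disjoint. By \eqref{eq:rates}, the left sides of \eqref{eq:G2} for these windows add up to at most $(t+o(1))mL$. They are nonnegative, so \eqref{eq:G2} holds with $\e_0$ for at least $\e_0m/4$ windows.

If $\e$ is small enough, it follows that $G(j,L,\e_0)$ occurs for at least $\e_0m/8$ values of $l$, for each $r$. Summing over $r$, we get $\mathcal N\gtrsim\e_0\e c_0n$. This contradicts $\mathcal N=o(n)$ and completes the proof.
\end{proof}

\appendix
\section{The examples}

We prove Proposition \ref{prop:ex} by a digit version of the constructions in \cite{KM,Wolff}. For $\cS\subset\mathbb N$, let $K(\cS)$ be the set of sums $\sum_{i\in\cS}x_i2^{-i}$ with $x_i\in\{0,1\}$, and let $\cS(n)=|\cS\cap[1,n]|$. The Hausdorff and packing dimensions of $K(\cS)$ are the lower and upper densities of $\cS$. We take
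\[
E=\{(x,ax+b):x\in K(\cS),\ a\in K(\cA),\ b\in K(\cB)\}.
\]

The sets $\cS,\cA,\cB$ are built in consecutive stages $(p,p^4]$, starting from a large $p$. On $(p,p^3]$, both $\cA$ and $\cB$ agree with a fixed set that has $t|I|/2+O(1)$ elements in each interval $I$. On $(p^3,p^4]$ they follow the patterns given below, whose densities add up to $t+o(1)$. Thus $\cA(n)+\cB(n)=tn+o(n)$, and the family of lines has Hausdorff and box dimension $t$. In particular, $\pdim E\le1+\min\{t,1\}$.

Let $n=p^4$. In both examples, $\cB\cap(p^3,n]$ is a union of $o(n/\log n)$ intervals, and it contains all elements of $\cS+(\cA\cap(p^3,n])$ up to $n$. Fix the first $n$ digits of $x$ and the first $p^3$ digits of $a$ and $b$. Up to an error $O(n2^{-n})$, the rest of $ax+b$ has the form $\sum m_l2^{-l}$, where $l$ ranges over $\cB\cap(p^3,n]$ and $0\le m_l\le n$. An interval of $\cB$ of length $\lambda$ contributes at most $2n2^\lambda$ values to this sum. Therefore
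\begin{equation}\label{eq:count}
|E|_{2^{-n}}\le2^{\cS(n)+\cB(n)+o(n)}.
\end{equation}
Below, $\{\cdot\}$ denotes the fractional part.

\begin{proof}[Proof of Proposition \ref{prop:ex}]
(i) Put $u=s/\rho$, and fix a set $\cS_0$ with $\rho|I|+O(1)$ elements in each interval $I$. On the ranges indicated above, let
\[
i\in\cS\iff i\in\cS_0\text{ and }\{i/p^2\}<u,
\]
\[
j\in\cA\iff\{j/p^2\}<\tfrac{t-u}2,\qquad l\in\cB\iff\{l/p^2\}<\tfrac{t+u}2 .
\]
The digits $i\le p$ from earlier stages also satisfy $\{i/p^2\}<u$, so the required inclusion holds. The set $\cS$ has lower density $s$ and upper density $\rho$, and $\cS(n)=sn+o(n)$. Now \eqref{eq:count} gives $\hdim E\le s+(t+u)/2$.

(ii) Put $q=\lfloor\sqrt p\rfloor$ and $\vartheta=(t-s)/(2(1-s))\in(0,1)$. Let
\begin{align*}
i\in\cS&\iff\{i/q\}<s,\\
j\in\cA&\iff\{j/p^2\}<\vartheta\ \text{ and }\ \{j/q\}<\vartheta(1-s),\\
l\in\cB&\iff\{l/p^2\}<\vartheta+1/p\ \text{ or }\ \{l/q\}<s+\vartheta(1-s).
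\end{align*}
Then $\cS$ has density $s$. A sum $i+j\le n$ satisfies the first condition defining $\cB$ if $i\le p$, and the second if $i>p$. The limiting densities of the patterns for $\cA$ and $\cB$ are $\vartheta^2(1-s)$ and $1-(1-\vartheta)^2(1-s)$. They add up to $t$, and the second is less than $\min\{t,1\}$. By \eqref{eq:count}, $\hdim E\le s+t-\vartheta^2(1-s)$, as claimed.
\end{proof}

\end{document}
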